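\documentclass[11pt]{amsproc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\usepackage[margin=1.25in]{geometry}

\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\F{{\mathbb F}}
\def\K{{\mathbf k}}
\def\ev{\mathrm{ev}}
\def\HH{\mathrm{HH}}
\def\Cl{\mathrm{Cl}}
\DeclareMathOperator*{\colim}{colim}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ind}{ind}

\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{thm}[lem]{Theorem}
\newtheorem{cor}[lem]{Corollary}
\newtheorem{defn}[lem]{Definition}
\newtheorem{rem}[lem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\begin{abstract}
An old question asks whether the symplectic cohomology of a Liouville manifold, or equivalently its Rabinowitz Floer cohomology, must be either zero or infinite-dimensional. For cotangent bundles it asks whether the free loop space of a closed manifold can have finite total homology. We prove that the integral homology of the free loop space of a non-contractible finite complex is never finitely generated, and that the same holds for both Floer groups of every cotangent bundle. Over a field, a closed manifold can have finite-dimensional loop homology only if its fundamental group is an infinite torsion group. The main tool is an inequality for Betti numbers obtained from commuting power maps. It also yields infinitely many closed geodesics for every Riemannian metric when the fundamental group has finitely many conjugacy classes and is not a torsion group.
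\end{abstract}

\title{Power maps and the size of Rabinowitz Floer cohomology}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{Rabinowitz Floer cohomology}

The Rabinowitz Floer cohomology $RFH^{*}(M)$ of a Liouville manifold $M$ is assembled from the symplectic cohomology $SH^{*}(M)$ and its linear dual \cite{CFO, CO}. Under a nondegeneracy hypothesis it is the Hochschild homology of the wrapped Fukaya category with coefficients in the Rabinowitz Fukaya category \cite{GGV}, and Gao \cite{Gao} explains the self-duality of these objects by a categorical residue. The residue is modelled on Tate's, and so belongs to infinite-dimensional linear algebra. On the open-string side this is unavoidable: a nonzero wrapped Fukaya category of a Weinstein manifold is never proper \cite{Gan}.

The closed-string counterpart is a folk question, recorded in \cite{Gan} and \cite[\S1.2.6]{CHK}: must $SH^{*}(M)$ be zero or infinite-dimensional? Ganatra points out that the answer is not known even for $M=T^{*}Q$, where the question concerns the homology of the free loop space $LQ$. It is affirmative when $Q$ is simply connected \cite{VS}, and for trivial reasons when $\pi_{1}(Q)$ has infinitely many conjugacy classes. The remaining manifolds have to be excluded by hypothesis in applications; see \cite[\S 12]{Rit} and \cite{AF}. Our first result settles the integral question for all cotangent bundles.

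\begin{thm}\label{thm: floer}
Let $Q$ be a closed connected manifold of positive dimension.
\begin{enumerate}[label=(\roman*)]
\item The groups $SH^{*}(T^{*}Q;\Z)$ and $RFH^{*}(T^{*}Q;\Z)$ are not finitely generated.
\item Let $\K$ be a field, and assume that $Q$ is spin or that $\K$ has characteristic two. Then $SH^{*}(T^{*}Q;\K)$ and $RFH^{*}(T^{*}Q;\K)$ are infinite-dimensional, except possibly when $\pi_{1}(Q)$ is an infinite torsion group with finitely many conjugacy classes and no element of order $\operatorname{char}\K$.
\end{enumerate}
\end{thm}

The spin assumption in (ii) only serves to trivialize the local system in Viterbo's isomorphism. No such assumption is made in (i).

\subsection{Free loop spaces}

Theorem \ref{thm: floer} rests on a statement that has nothing to do with manifolds.

\begin{thm}\label{thm: loops}
Let $X$ be a connected finite CW complex with fundamental group $G$ and universal cover $\tilde X$, and let $\K$ be a field. Then $H_{*}(LX;\K)$ is infinite-dimensional in each of the following cases:
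\begin{enumerate}[label=(\roman*)]
\item $G$ has an element of infinite order;
\item $\K$ has characteristic $p>0$ and $G$ has an element of order $p$;
\item $G$ is finite and $\tilde H_{*}(\tilde X;\Q)\neq0$;
\item $\K$ has characteristic $p>0$, $G$ is trivial and $\tilde H_{*}(X;\K)\neq 0$.
\end{enumerate}
Consequently, $H_{*}(LX;\Z)$ is finitely generated only if $X$ is contractible.
\end{thm}

The central case is (i). There is something to prove only if the powers of an element of infinite order fall into finitely many conjugacy classes. This happens in finitely generated groups \cite{Osin}. We do not know whether it can happen in a finitely presented group, and the proof goes around that question. It shows that each conjugacy between powers costs homology in the free loop space. Write $L_{g}X$ for the component of $LX$ determined by $g\in G$.

\begin{thm}\label{thm: inequality}
Let $X$ be a connected CW complex of dimension $n$, not necessarily finite, and let $g\in\pi_{1}(X)$ have infinite order. Suppose that $g$ is conjugate to each of $g^{m_{1}},\ldots,g^{m_{r}}$, where $r>n$ and the positive integers $m_{1},\ldots,m_{r}$ are multiplicatively independent. Then for every field $\K$,
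\begin{equation}\label{inequality}
\sum_{j=1}^{n}\binom{r}{n-j}\dim H_{j}(L_{g}X;\K)\ \geq\ \binom{r}{n+1}.
\end{equation}
\end{thm}

The idea is short. The maps which traverse a loop $m_{i}$ times are commuting self-maps of $L_{g}X$, so they have a mapping torus $Z\to T^{r}$. If $L_{g}X$ has little homology, then $H_{n+1}(Z)\to H_{n+1}(T^{r})$ cannot vanish. But $Z\to T^{r}$ factors up to homotopy through a covering space of $X$, which has dimension $n$.

The use of conjugacies among powers of one element goes back at least to \cite{BTZ} in geometry and to \cite{Lin} in algebra. We have not seen the mapping torus argument or the inequality \eqref{inequality} elsewhere. The other cases adapt known methods. Cases (ii) and (iv) use a homological form of the Segal conjecture for free loop spaces, in the spirit of \cite{BHM}. We derive it from the exactness of the Tate power \cite{Lur, NS}; related localization theorems in Floer theory are in \cite{SZ}. We claim no novelty for (iv) itself. Case (iii) combines the cocycles of Vigu\'e-Poirrier and Sullivan \cite{VS} with the model for twisted loops of \cite{GHV} and a fact about finite groups related to \cite{Kar}.

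\subsection{Closed geodesics}

It is a classical problem whether a closed Riemannian manifold of dimension at least two with infinite fundamental group has infinitely many closed geodesics; see \cite{BH, RT}. Minimizing length in free homotopy classes produces only finitely many geodesics if there are only finitely many classes. Ballmann, Thorbergsson and Ziller \cite{BTZ} treated this situation for generic metrics. Theorem \ref{thm: inequality} removes the genericity whenever there is an element of infinite order.

Call $\gamma\in\pi_{1}(Q)$ \emph{distorted} if it has infinite order and its stable length
\[
|\gamma|_{\infty}=\lim_{k\to\infty}d(x,\gamma^{k}x)/k,\qquad x\in\tilde Q,
\]
vanishes. The condition does not depend on the metric. An element of infinite order is distorted as soon as two of its positive powers are conjugate.

\begin{thm}\label{thm: geodesics}
Let $Q$ be a closed connected manifold whose fundamental group contains a distorted element. Then every Riemannian metric on $Q$ has infinitely many geometrically distinct closed geodesics. In particular, this holds if $\pi_{1}(Q)$ has finitely many conjugacy classes and is not a torsion group.
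\end{thm}

\begin{rem}
We do not answer the folk question for general Liouville manifolds. An affirmative answer there would imply the Weinstein conjecture for their boundaries \cite{Gan}, and our argument needs power maps defined on a space. We also do not remove the exception in Theorem \ref{thm: floer}(ii), and Theorem \ref{thm: geodesics} does not cover all infinite fundamental groups.
\end{rem}

\subsection*{Overview of the paper}

In \S\ref{section: tori} we fix notation and estimate the homology of a mapping torus of commuting maps. Theorem \ref{thm: inequality} is proved in \S\ref{section: infinite order}. Positive characteristic is the subject of \S\ref{section: tate}. In \S\ref{section: finite} we treat finite fundamental groups and complete the proof of Theorem \ref{thm: loops}. Theorems \ref{thm: floer} and \ref{thm: geodesics} are deduced in \S\ref{section: floer} and \S\ref{section: geodesics}.

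\section{Loop spaces and mapping tori}\label{section: tori}

\subsection{Notation}

Spaces are compactly generated. Homology has coefficients in a field $\K$ unless stated otherwise. For a space or a chain complex $Y$ we put $b_{j}(Y)=\dim H_{j}(Y)$ and $b(Y)=\sum_{j}b_{j}(Y)$, allowing the value $\infty$.

Let $X$ be a connected CW complex with fundamental group $G$. Let $LX$ be the space of maps $\R/\Z\to X$, and let $\ev:LX\to X$ be evaluation at $0$. This is a fibration with fibres $\Omega_{x}X$. The components of $LX$ correspond to conjugacy classes in $G$. For a conjugation-invariant subset $S\subset G$ we write $L_{S}X$ for the corresponding union of components. Thus $L_{1}X$ consists of the contractible loops. We write $\Omega_{x}^{0}X$ for the component of the constant loop in $\Omega_{x}X$.

For $m\geq1$ the \emph{power map} $P_{m}:LX\to LX$ is given by $(P_{m}y)(t)=y(mt)$. We have the strict identities and the inclusion
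\begin{equation}\label{power maps}
P_{m}\circ P_{m'}=P_{mm'},\qquad \ev\circ P_{m}=\ev,\qquad P_{m}(L_{g}X)\subset L_{g^{m}}X.
\end{equation}

\subsection{Mapping tori of commuting maps}

Let $e_{1},\ldots,e_{r}$ be the standard basis of $\R^{r}$, and let $T^{r}=\R^{r}/\Z^{r}$.

\begin{defn}\label{def: torus}
The mapping torus of commuting maps $f_{1},\ldots,f_{r}:Y\to Y$ is the quotient $Z$ of $Y\times[0,1]^{r}$ by the relations
\[
(y,t)\sim(f_{i}(y),\,t-e_{i})\quad\text{whenever } t_{i}=1.
\]
It comes with the projection $\tau:Z\to T^{r}$, $\tau(y,t)=t$.
\end{defn}

The maps $f_{i}$ need not be homotopy equivalences. Since they commute, every point of $Z$ has a unique representative with $t\in[0,1)^{r}$.

\begin{lem}\label{lem: rank}
If $Y$ is path-connected and $1\le s\le r$, then the rank of $\tau_{*}:H_{s}(Z)\to H_{s}(T^{r})$ is at least
\[
\binom{r}{s}-\sum_{j=1}^{s-1}\binom{r}{s-j-1}b_{j}(Y).
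\]
\end{lem}
\begin{proof}
Give $T^{r}$ its product cell structure, with $\binom{r}{s}$ cells of dimension $s$, and let $Z_{s}$ be the preimage of the $s$-skeleton. Then $Z_{s}$ is obtained from $Z_{s-1}$ by attaching $\binom rs$ copies of $Y\times[0,1]^{s}$ along $Y\times\partial[0,1]^{s}$. The spectral sequence of this filtration has
\[
E^{1}_{s,j}=H_{j}(Y)^{\oplus\binom{r}{s}}.
\]
The map $\tau$ induces a morphism to the spectral sequence of the skeletal filtration of $T^{r}$. The latter is concentrated in the row $j=0$ and has no differentials. As $Y$ is path-connected, the morphism is an isomorphism on the row $j=0$ of the first page. Therefore $d^{1}$ vanishes on that row, and the image of $\tau_{*}$ is the subspace $E^{\infty}_{s,0}\subset E^{1}_{s,0}=H_{s}(T^{r})$.

This subspace is cut out by the successive differentials $d^{j+1}:E^{j+1}_{s,0}\to E^{j+1}_{s-j-1,j}$ for $1\leq j\leq s-1$. The target of $d^{j+1}$ has dimension at most $\binom{r}{s-j-1}b_{j}(Y)$.
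\end{proof}

\section{Elements of infinite order}\label{section: infinite order}

In this section $X$ is a connected CW complex of dimension $n$ and $\K$ is arbitrary.

\subsection{A height function}

The only property of elements of infinite order that we need is the following.

\begin{lem}\label{lem: height}
Let $G_{\infty}$ be the set of elements of infinite order in a group $G$, and let $m_{1},\ldots,m_{r}$ be multiplicatively independent positive integers. There is a function $v:G_{\infty}\to\Z^{r}$ such that
\[
v(h^{m_{i}})=v(h)+e_{i}\qquad\text{for all } h\in G_{\infty}\text{ and all } i.
\]
\end{lem}
\begin{proof}
Call $h,h'\in G_{\infty}$ equivalent if a positive power of $h$ equals a positive power of $h'$. Choose an element $h_{0}$ in each equivalence class. For $h$ in the class of $h_{0}$, write $h_{0}^{a}=h^{b}$ with $a,b\geq1$ and set $\nu(h)=a/b$. If also $h_{0}^{a'}=h^{b'}$, then $h_{0}^{ab'}=h_{0}^{a'b}$, so $ab'=a'b$. Hence $\nu:G_{\infty}\to\Q_{>0}$ is well defined, and $\nu(h^{m})=m\,\nu(h)$.

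Since the $m_{i}$ are independent and $\Q^{r}$ is divisible, there is a homomorphism $u$ from the multiplicative group $\Q_{>0}$ to $\Q^{r}$ with $u(m_{i})=e_{i}$. Let $v(h)$ be the coordinatewise integer part of $u(\nu(h))$.
\end{proof}

\subsection{The inequality}

Let $g$ and $m_{1},\ldots,m_{r}$ be as in Theorem \ref{thm: inequality}, and put $Y=L_{g}X$. By \eqref{power maps}, the maps $P_{m_{1}},\ldots,P_{m_{r}}$ preserve $Y$ and commute. Let $\tau:Z\to T^{r}$ be their mapping torus. Since they also preserve the base point of each loop, evaluation extends to a map
\[
\ev:Z\to X,\qquad \ev(y,t)=y(0).
\]

\begin{lem}\label{lem: kernel}
The kernel of $\ev_{*}:\pi_{1}(Z)\to G$ is contained in the kernel of $\tau_{*}:\pi_{1}(Z)\to\Z^{r}$.
\end{lem}
\begin{proof}
Let $Z'=Z\times_{X}\tilde X$. This is the mapping torus of the maps $(y,\tilde x)\mapsto(P_{m_{i}}y,\tilde x)$ on $Y'=Y\times_{X}\tilde X$. For $(y,\tilde x)\in Y'$, let $h(y,\tilde x)\in G$ be the deck transformation taking $\tilde x$ to the endpoint of the lift of $y$ that starts at $\tilde x$. The function $h$ is locally constant. Its values are conjugate to $g$, so they lie in $G_{\infty}$, and
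\[
h(P_{m}y,\tilde x)=h(y,\tilde x)^{m}.
\]
With $v$ as in Lemma \ref{lem: height}, the formula
\[
(y,\tilde x,t)\longmapsto v(h(y,\tilde x))+t
\]
respects the relations of Definition \ref{def: torus}. It thus defines a continuous map $Z'\to\R^{r}$ lifting $Z'\to Z\to T^{r}$.

A loop in $Z$ whose image in $X$ is contractible lifts to a loop in $Z'$. Its image in $T^{r}$ then lifts to a loop in $\R^{r}$, and so is contractible.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: inequality}]
Replace $Z$ by a CW approximation. Let $N\subset G$ be the image of $\ev_{*}$ and let $X_{N}\to X$ be the corresponding covering space. Then $\ev$ lifts to a map $\tilde\ev:Z\to X_{N}$. By Lemma \ref{lem: kernel}, the homomorphism $\tau_{*}$ factors through a homomorphism $N\to\Z^{r}$. The latter is induced by a map $\sigma:X_{N}\to T^{r}$, and $\tau$ is homotopic to $\sigma\circ\tilde\ev$, because $T^{r}$ is a $K(\Z^{r},1)$.

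The complex $X_{N}$ has dimension $n$. Hence $\tau_{*}$ vanishes on $H_{n+1}(Z)$, and Lemma \ref{lem: rank} with $s=n+1$ gives \eqref{inequality}.
\end{proof}

\begin{cor}\label{cor: finitely many classes}
Let $\gamma\in G$ have infinite order, and suppose that its positive powers lie in finitely many conjugacy classes. Then there are a positive power $g$ of $\gamma$ and an integer $1\leq j\leq n$ such that $b_{j}(L_{g}X)=\infty$.
\end{cor}
\begin{proof}
The multiplicative monoid of positive integers acts on the finite set $S=\{[\gamma^{a}]:a\geq1\}$ by $m\cdot[h]=[h^{m}]$. Let $S_{0}\subset S$ be a minimal non-empty invariant subset. Since the monoid is commutative, $m\cdot S_{0}$ is again invariant, and therefore equals $S_{0}$. So every $m$ permutes $S_{0}$, and $m^{e}$ acts trivially on it for $e=|S_{0}|!$.

Choose a positive power $g$ of $\gamma$ with $[g]\in S_{0}$. Then $g$ is conjugate to $g^{p^{e}}$ for every prime $p$, so \eqref{inequality} holds for this $g$ and all $r>n$. If $b_{1}(L_{g}X),\ldots,b_{n}(L_{g}X)$ were finite, the left side would be $O(r^{n-1})$ as $r\to\infty$. The right side is a polynomial in $r$ of degree $n+1$, a contradiction.
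\end{proof}

\section{The Tate construction}\label{section: tate}

In this section $\K=\F_{p}$ and $X$ is a connected finite complex, which we may take to be simplicial. The cyclic group $C=\Z/p$ acts on $LX$ by rotating loops.

\subsection{Some basic facts}

We work in the derived $\infty$-category $D(\K)$, with homological grading. For an object $W$ with an action of $C$, let $W^{tC}$ be its Tate construction. A \emph{Tate equivalence} is an equivariant map that becomes an equivalence after applying $(-)^{tC}$. Put
\[
T(V)=(V^{\otimes p})^{tC}\qquad\text{for } V\in D(\K),
\]
where $C$ permutes the factors cyclically. We use three standard facts.
\begin{enumerate}[label=(T\arabic*)]
\item The functor $(-)^{tC}$ is exact, and it vanishes on induced objects $\K[C]\otimes V$.
\item If $b(W)<\infty$, then $b_{0}(W^{tC})\leq b(W)$.
\item The functor $T$ is exact. If $b(V)<\infty$, then $b_{0}(T(V))=b(V)$.
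\end{enumerate}
For (T2), note that $W$ is an iterated extension of $b(W)$ shifts of the trivial module $\K$, and that $\K^{tC}$ has one-dimensional homology in every degree. The exactness in (T3) is \cite[Proposition 2.2.3]{Lur}; see also \cite[Proposition III.1.1]{NS}. It holds because the mixed terms in the $p$-th power of an extension are induced. The formula in (T3) follows by writing $V$ as a sum of shifts of $\K$.

A local system on $X$ is a functor $x\mapsto V_{x}$ from the fundamental $\infty$-groupoid of $X$ to $D(\K)$. The chains on the total space of a fibration over $X$ are the colimit of the chains on the fibres. As $X$ is finite, a colimit over $X$ is a finite colimit. It therefore commutes with the exact functors $(-)^{tC}$ and $T$.

\subsection{Localization}

For a conjugacy class $\delta\subset G$, put $\sqrt\delta=\{g\in G:g^{p}\in\delta\}$. Let $D_{\delta}$ be the space of $p$-tuples of loops that have a common base point $x$ and all represent the same element of $\pi_{1}(X,x)$, this element lying in $\sqrt\delta$. Concatenation embeds $D_{\delta}$ in $L_{\delta}X$, and $C$ acts on it by permuting the loops cyclically.

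\begin{prop}\label{prop: localization}
The map $C_{*}(D_{\delta})\to C_{*}(L_{\delta}X)$ is a Tate equivalence, and
\begin{equation}\label{segal}
C_{*}(L_{\delta}X)^{tC}\simeq T\big(C_{*}(L_{\sqrt\delta}X)\big).
\end{equation}
\end{prop}
\begin{proof}
Evaluation at the points $0,1/p,\ldots,(p-1)/p$ is an equivariant map $L_{\delta}X\to X^{p}$, and it is a fibration. Let $E_{\delta}$ be the preimage of the diagonal. Since $p$ is prime, $X^{p}$ is obtained from the diagonal by attaching finitely many free orbits of cells. Taking preimages gives a finite filtration of $C_{*}(L_{\delta}X,E_{\delta})$ with induced quotients. By (T1), the map $C_{*}(E_{\delta})\to C_{*}(L_{\delta}X)$ is a Tate equivalence.

Both $E_{\delta}$ and $D_{\delta}$ fibre over $X$, with $C$ acting trivially on the base. Their fibres over $x$ are unions of components of $(\Omega_{x}X)^{p}$, and these components are indexed by tuples $(g_{1},\ldots,g_{p})\in\pi_{1}(X,x)^{p}$. Consider three such unions:
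\begin{itemize}
\item $E_{\delta,x}$, given by the tuples whose product lies in $\delta$;
\item $F_{\delta,x}$, given by the tuples with all entries in $\sqrt\delta$;
\item $D_{\delta,x}$, given by the constant tuples with entry in $\sqrt\delta$.
\end{itemize}
The constant tuples in either of the first two sets are exactly those of the third. The group $C$ acts freely on non-constant tuples, so the chains on $E_{\delta,x}\setminus D_{\delta,x}$ and on $F_{\delta,x}\setminus D_{\delta,x}$ are induced. Hence the inclusions give equivalences
\[
C_{*}(E_{\delta,x})^{tC}\xleftarrow{\ \sim\ }C_{*}(D_{\delta,x})^{tC}\xrightarrow{\ \sim\ }C_{*}(F_{\delta,x})^{tC}=T(V_{x})
\]
of local systems on $X$. Here $V_{x}$ is the chain complex of the fibre of $L_{\sqrt\delta}X$ over $x$, and the last identification is the K\"unneth formula.

Now take colimits over $X$. The left equivalence shows that $C_{*}(D_{\delta})\to C_{*}(E_{\delta})$ is a Tate equivalence. The right one gives
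\[
C_{*}(D_{\delta})^{tC}\simeq\colim_{X}T(V_{x})\simeq T\big(\colim_{X}V_{x}\big)=T\big(C_{*}(L_{\sqrt\delta}X)\big).\qedhere
\]
\end{proof}

\subsection{Two consequences}

\begin{cor}\label{cor: p torsion}
If $G$ has an element of order $p$, then $b(LX)=\infty$.
\end{cor}
\begin{proof}
Suppose that $b(LX)<\infty$. Then $G$ has finitely many conjugacy classes. The $p$-th power map on this finite set is not injective, so it is not surjective. Thus $\sqrt\delta$ is empty for some class $\delta$. On the other hand, \eqref{segal}, (T2) and (T3) give $b(L_{\sqrt\delta}X)\leq b(L_{\delta}X)$ for every $\delta$. The sets $\sqrt\delta$ partition $G$, so
\[
b(LX)=\sum_{\delta:\sqrt\delta\neq\varnothing}b(L_{\sqrt\delta}X)\leq\sum_{\delta:\sqrt\delta\neq\varnothing}b(L_{\delta}X)<b(LX),
\]
which is absurd.
\end{proof}

\begin{cor}\label{cor: connectivity}
Suppose that $G$ has no element of order $p$ and that $\tilde H_{*}(\Omega^{0}_{x}X)\neq0$. Let $d\geq1$ be the lowest degree of this reduced homology. If the coinvariants $H_{d}(\Omega_{x}^{0}X)_{G}$ are nonzero, then $b(L_{1}X)=\infty$.
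\end{cor}
\begin{proof}
The constant loop and the augmentation split the local system $C_{*}(\Omega^{0}_{x}X)$ as $\K\oplus\bar V_{x}$. Let $R=C_{*}(L_{1}X,X)$ be the chains relative to the constant loops, with the rotation action. Forgetting the action, we have $R\simeq\colim_{X}\bar V_{x}$. So $R$ has no homology below degree $d$, and $H_{d}(R)=H_{d}(\Omega^{0}_{x}X)_{G}\neq0$.

For the trivial class $\delta=\{1\}$ we have $\sqrt\delta=\{1\}$, and the fibre of $D_{\delta}$ is $(\Omega^{0}_{x}X)^{p}$. Its chain complex decomposes equivariantly, and naturally in $x$, as
\[
(\K\oplus\bar V_{x})^{\otimes p}=\K\oplus\bar V_{x}^{\otimes p}\oplus I_{x},
\]
where $\K$ comes from the constant loops and $I_{x}$ is induced. Put $W=\colim_{X}\bar V_{x}^{\otimes p}$. By Proposition \ref{prop: localization}, the resulting map $W\to R$ is a Tate equivalence. Moreover $W^{tC}\simeq\colim_{X}T(\bar V_{x})\simeq T(R)$.

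The homology of $W$ lies in degrees at least $pd>d$. So $W\to R$ factors equivariantly through the truncation $R'=\tau_{>d}R$, and $W^{tC}$ is a retract of $(R')^{tC}$. If $b(L_{1}X)$ were finite, then $b(R)$ would be finite, and (T2) and (T3) would give
\[
b(R)=b_{0}(W^{tC})\leq b_{0}\big((R')^{tC}\big)\leq b(R')=b(R)-b_{d}(R)<b(R).\qedhere
\]
\end{proof}

\section{Finite fundamental groups}\label{section: finite}

When $G$ is finite, one cannot simply pass from $L\tilde X$ to $L_{1}X$ by taking invariants. For instance, $L_{1}\R P^{2}$ has the rational homology of a point. We have to find a suitable component.

\subsection{Choosing a component}

Write $C_{N}(g)$ for the centralizer of $g$ in a group $N$, and $E^{g}$ for the fixed subspace of $g$ in a representation $E$.

\begin{lem}\label{lem: determinant}
Let a finite group $N$ act linearly on a finite-dimensional real vector space $E$. There is an element $g\in N$ such that $\det(h|_{E^{g}})=1$ for all $h\in C_{N}(g)$.
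\end{lem}
\begin{proof}
Choose an invariant inner product and let $\Cl(E)$ be the complex Clifford superalgebra. The crossed product $\Cl(E)\rtimes N$, with $N$ in even degree, is a nonzero finite-dimensional semisimple superalgebra. Its simple factors are matrix superalgebras or matrix algebras over $\Cl(\R)$ \cite{Wall}. These carry the supertrace and the odd trace respectively. So there is a nonzero linear functional $\phi$ on $\Cl(E)\rtimes N$ that vanishes on supercommutators.

Choose $g$ such that the functional $\phi_{g}(c)=\phi(cg)$ on $\Cl(E)$ is nonzero. It vanishes on the elements
\[
t(e,c)=ec-(-1)^{|c|}c\,g(e),\qquad e\in E,\quad c\in\Cl(E)\text{ homogeneous}.
\]
In the associated graded algebra $\Lambda E\otimes\C$, the element $t(e,c)$ has leading term $(e-ge)\wedge c$. Since $E=E^{g}\oplus(1-g)E$, induction on the filtration degree shows that $\Cl(E)$ is spanned by $\Cl(E^{g})$ and the elements $t(e,c)$.

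For $e\in E^{g}$ and $c\in\Cl(E^{g})$, the element $t(e,c)$ is twice the contraction of $c$ with $e$. Such contractions give all monomials in an orthonormal basis of $E^{g}$ except the top one, $\omega$. Hence $\phi(\omega g)\neq0$. Finally, for $h\in C_{N}(g)$,
\[
\phi(\omega g)=\phi(h\,\omega g\,h^{-1})=\det(h|_{E^{g}})\,\phi(\omega g).\qedhere
\]
\end{proof}

\subsection{Twisted loops}

\begin{prop}\label{prop: finite}
Let $X$ be a connected finite complex with $G$ finite and $\tilde H_{*}(\tilde X;\Q)\neq0$. Then $H^{*}(L_{g}X;\Q)$ is infinite-dimensional for some $g\in G$.
\end{prop}
\begin{proof}
Let $A=(\Lambda V,d)$ be an equivariant minimal Sullivan model of $\tilde X$. This means that $G$ acts linearly on $V$, commuting with $d$, and that the quasi-isomorphism from $A$ to the polynomial forms on $\tilde X$ is equivariant \cite[\S3.3]{FOT}.

\emph{Step 1: a model for $L_{g}X$} (compare \cite{GHV}). The component $L_{g}X$ is the quotient, by the free action of $C_{G}(g)$, of the space $\mathcal P_{g}$ of paths $y$ in $\tilde X$ with $y(1)=g\,y(0)$. So $H^{*}(L_{g}X;\Q)=H^{*}(\mathcal P_{g};\Q)^{C_{G}(g)}$. The Eilenberg--Moore isomorphism is natural, so it identifies $H^{*}(\mathcal P_{g};\Q)$ equivariantly with the Hochschild homology $\HH(A,A_{g})$, where $A_{g}$ is $A$ with one of the two actions twisted by $g$.

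The ideal generated by $(1-g)A$ is preserved by $d$, and the quotient is a minimal Sullivan algebra $B=(\Lambda V^{g},d)$. We claim that $\HH(A,A_{g})\to\HH(B,B)$ is an isomorphism. Filter the normalized Hochschild complexes, which are finite-dimensional in each degree, by word length in $V$. Since $d$ raises word length, we reduce to the case $d=0$. By the K\"unneth formula it then suffices to show that $\HH(\Lambda V',(\Lambda V')_{g})=\Q$ for $V'=(1-g)V$. This group is computed by the Koszul complex of the invertible map $1-g:V'\to V'$, which proves the claim.

The natural Hochschild--Kostant--Rosenberg map now gives a $C_{G}(g)$-equivariant isomorphism
\begin{equation}\label{twisted model}
H^{*}(\mathcal P_{g};\Q)\cong H^{*}(\Lambda V^{g}\otimes\Lambda\bar V^{g},D).
\end{equation}
Here $\bar V^{g}$ is $V^{g}$ with degrees lowered by one, $Dv=dv$, and $D\bar v=-s(dv)$, where $s$ is the derivation with $sv=\bar v$ and $s\bar v=0$.

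\emph{Step 2: the cocycles.} The space $V$ has elements of odd degree, since otherwise $d=0$ and $H^{*}(\tilde X;\Q)$ would be a nontrivial polynomial algebra. Let $q\geq 3$ be the lowest odd degree in $V$, let $U$ be the part of $V$ of degree $q$, and let $E$ be the part of degree less than $q$. By minimality and for degree reasons, $dE=0$ and $dU\subset\Lambda E$.

Let $N\subset G$ be the kernel of the action on $U$. Choose $g\in N$ by applying Lemma \ref{lem: determinant} to $E\otimes\R$. Then $U\subset V^{g}$. The space $\bar E^{g}$ is odd and $\bar U$ is even. Let $\omega$ be the product of a basis of $\bar E^{g}$. We have $D\omega=0$, and $D\bar U$ lies in the ideal generated by $\bar E^{g}$, which annihilates $\omega$. Thus all elements of $\omega\cdot\Sym(\bar U)$ are cocycles. By minimality, the image of $D$ lies in the ideal generated by $V^{g}$, so no nonzero element of $\omega\cdot\Sym(\bar U)$ is exact. By \eqref{twisted model}, $H^{*}(\mathcal P_{g};\Q)$ contains the $C_{G}(g)$-representation
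\[
\det(E^{g})\otimes\Sym(U).
\]

\emph{Step 3: invariants.} By the choice of $g$, the character $\det(E^{g})$ is trivial on $C_{N}(g)$. It is therefore a $\pm1$-valued character of $C_{G}(g)/C_{N}(g)$, and this finite group acts faithfully on $U\neq0$. By the normal basis theorem for the fraction field of $\Sym(U)$, the character occurs in $\Sym(U)$. Multiplying by powers of an invariant of positive degree, we see that it occurs infinitely often. Hence $H^{*}(\mathcal P_{g};\Q)^{C_{G}(g)}$ is infinite-dimensional.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: loops}]
Betti numbers depend only on the characteristic of $\K$. In case (i), either $G$ has infinitely many conjugacy classes and $b_{0}(LX)=\infty$, or Corollary \ref{cor: finitely many classes} applies. Case (ii) is Corollary \ref{cor: p torsion}. In case (iii), the integral homology of $LX$ is finitely generated in each degree. So its Betti numbers over $\K$ are at least the rational ones, and Proposition \ref{prop: finite} applies. In case (iv), the path fibration shows that $\tilde H_{*}(\Omega_{x}X;\K)\neq0$, and Corollary \ref{cor: connectivity} applies.

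Suppose finally that $X$ is not contractible. If $G\neq1$, then $G$ has an element of infinite or prime order. If $G=1$, then $\tilde H_{*}(X;\F_{p})\neq0$ for some $p$. In every case $H_{*}(LX;\F_{p})$ is infinite-dimensional for some $p$. By the universal coefficient theorem, $H_{*}(LX;\Z)$ is not finitely generated.
\end{proof}

\section{Floer theory of cotangent bundles}\label{section: floer}

\subsection{Two known results}

We use Viterbo's theorem in its integral form, for which see \cite{Abo} and also \cite{Kra, AS}.

\begin{thm}\label{thm: viterbo}
For a closed manifold $Q$ there is a local system $\eta$ of free rank one $\Z$-modules on $LQ$ such that, up to regrading,
\[
SH^{*}(T^{*}Q;\Z)\cong H_{*}(LQ;\eta).
\]
If $Q$ is orientable, the monodromy of $\eta$ along a loop in $LQ$, viewed as a map $u:T^{2}\to Q$, is $(-1)^{\langle w_{2}(Q),u_{*}[T^{2}]\rangle}$.
\end{thm}

By the universal coefficient theorem, $SH^{*}(T^{*}Q;\K)$ and $H_{*}(LQ;\eta\otimes\K)$ then have the same dimension for every field $\K$.

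Second, for a Liouville manifold $M$ there is an exact sequence \cite{CFO, CO}
\begin{equation}\label{les}
SH_{*}(M)\xrightarrow{\ c\ }SH^{*}(M)\longrightarrow RFH^{*}(M)
\end{equation}
in which, suppressing degree shifts, the continuation map $c$ factors through the ordinary cohomology $H^{*}(M)$. In the conventions of \cite{Gao}, this is the sequence of the mapping cone that defines $RFH^{*}(M)$. The image of $c$ is thus finitely generated. So if $SH^{*}(M)$ is not finitely generated over $\Z$ or over $\K$, neither is $RFH^{*}(M)$.

\subsection{Infinite generation}

\begin{proof}[Proof of Theorem \ref{thm: floer}]
By \eqref{les} it is enough to treat symplectic cohomology. Let $G=\pi_{1}(Q)$.

For (i), it suffices to find a prime $p$ such that $H_{*}(LQ;\eta\otimes\F_{p})$ is infinite-dimensional. The local system $\eta\otimes\F_{2}$ is trivial. If $G$ has an element of infinite or even order, or if $G$ is trivial, then Theorem \ref{thm: loops} allows us to take $p=2$.

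It remains to consider a nontrivial group $G$ all of whose elements have odd order. Then $Q$ is orientable, and we distinguish two cases.

Suppose that $w_{2}(Q)$ is nonzero on $\pi_{2}(Q)$. It then defines a nonzero $G$-invariant functional on $\pi_{2}(Q)\otimes\F_{2}=H_{1}(\Omega_{x}^{0}Q;\F_{2})$, so this module has nonzero coinvariants. Corollary \ref{cor: connectivity} with $d=1$ shows that we may again take $p=2$.

Suppose that $w_{2}(Q)$ vanishes on $\pi_{2}(Q)$. For each $g$ there is an exact sequence
\[
\pi_{2}(Q)\to\pi_{1}(L_{g}Q)\to G,
\]
and the monodromy of $\eta$ is trivial on the image of $\pi_{2}(Q)$. It therefore factors through a subgroup of $G$, which has no nontrivial homomorphism to $\{\pm1\}$. So $\eta$ is trivial, and Theorem \ref{thm: loops}(ii) allows us to take for $p$ the order of any element of $G$ of prime order.

For (ii), the hypothesis makes $\eta\otimes\K$ trivial. Suppose that $H_{*}(LQ;\K)$ is finite-dimensional. Then $G$ has finitely many conjugacy classes. By Theorem \ref{thm: loops}(i) and (ii), it is a torsion group with no element of order $\operatorname{char}\K$. If it were finite, $\tilde Q$ would be a closed orientable manifold of positive dimension, contradicting Theorem \ref{thm: loops}(iii).
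\end{proof}

\begin{rem}
Albers and Frauenfelder obtain infinitely many leaf-wise intersection points in $T^{*}Q$, generically, under the hypothesis that $H_{*}(LQ;\F_{2})$ is infinite-dimensional \cite[Theorem 2.6]{AF}. The last paragraph verifies this hypothesis unless $\pi_{1}(Q)$ is an infinite group of odd exponent with finitely many conjugacy classes.
\end{rem}

\section{Closed geodesics}\label{section: geodesics}

\subsection{Morse theory of iterates}

Let $Q$ be a closed Riemannian manifold, and assume that it has only finitely many geometrically distinct closed geodesics. Then each non-constant closed geodesic $c$ gives an isolated critical circle of the energy functional on the Sobolev loop space, which is homotopy equivalent to $LQ$. Let $\ind(c)$ be its Morse index, let $c^{k}$ be its $k$-th iterate, and let $H^{\mathrm{loc}}_{*}(c)$ be the rational local homology of its critical circle. We need three classical results.
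\begin{enumerate}[label=(G\arabic*)]
\item (Gromoll--Meyer \cite{GM}.) The group $H^{\mathrm{loc}}_{*}(c)$ is finite-dimensional and vanishes in degrees below $\ind(c)$. For $g\neq1$, the rational Betti number $b_{j}(L_{g}Q)$ is at most the sum of $\dim H_{j}^{\mathrm{loc}}(c)$ over the critical circles in $L_{g}Q$.
\item (Bott \cite{Bott}.) Either $\ind(c^{k})\to\infty$ as $k\to\infty$, or $\ind(c^{k})=0$ for all $k$.
\item (Bangert--Klingenberg \cite[Theorem 3]{BK}.) Under our finiteness assumption, a closed geodesic $c$ with $H_{*}^{\mathrm{loc}}(c)\neq0$ and $\ind(c^{k})=0$ for all $k$ minimizes length in its free homotopy class.
\end{enumerate}

\subsection{Distorted elements}

\begin{proof}[Proof of Theorem \ref{thm: geodesics}]
Let $\gamma$ be distorted, and suppose that some metric has only finitely many geometrically distinct closed geodesics. Up to rotation, every closed geodesic is then an iterate of one of finitely many oriented prime geodesics. Let $S$ be the set of conjugacy classes of positive powers of $\gamma$.

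Assume first that $S$ is infinite. Every class in $S$ contains a closed geodesic of minimal length. So there is a prime geodesic $c$, of length $\ell$, such that for infinitely many $k$ the iterate $c^{k}$ is minimizing in a class belonging to $S$. Let $h\in\pi_{1}(Q)$ represent $c$. For these $k$ and any $x\in\tilde Q$ we have $d(x,h^{k}x)\geq k\ell$, so $|h|_{\infty}\geq\ell>0$. Stable length is homogeneous and invariant under conjugation, and a positive power of $h$ is conjugate to a positive power of $\gamma$. Hence $|\gamma|_{\infty}>0$, a contradiction.

Assume now that $S$ is finite. Corollary \ref{cor: finitely many classes} with $\K=\Q$ gives an element $g\neq1$ and a degree $j$ with $b_{j}(L_{g}Q)=\infty$. By (G1), some prime geodesic $c$ has infinitely many iterates $c^{k}$ that lie in $L_{g}Q$ and satisfy $H_{j}^{\mathrm{loc}}(c^{k})\neq0$. These iterates have index at most $j$, so by (G2) all iterates of $c$ have index zero. By (G3), each of these infinitely many iterates minimizes length in the single component $L_{g}Q$. This is impossible, since their lengths are distinct.

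For the last assertion, an element of infinite order in a group with finitely many conjugacy classes has two conjugate positive powers, and so is distorted.
\end{proof}

\end{document}
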